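# Which invariant operators survive curvature? Long operators, Lecomte's quantization problem, and CR sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete the classification of the conformally invariant linear differential operators that have curved analogues. In even dimensions, no long operator has one except the critical power of the Laplacian. We also prove that Lecomte's problem has a positive answer at all weights, including the critical ones: a natural projectively or conformally invariant quantization of operators on densities exists exactly when an equivariant one exists on flat space. Finally, every CR invariant power of the sub-Laplacian on the sphere has a curved analogue, in every dimension.

## 1. Introduction

Lecomte [L1] determined when the symbol sequence for differential operators on densities splits equivariantly under $\mathfrak{sl}_{n+1}$. He then asked whether such quantizations persist on curved projective and conformal manifolds [L2]. This is the bilinear case of a basic question about invariant operators.

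A *curved analogue* of an invariant operator on flat space is a natural operator that depends only on the geometric structure and reduces to the given operator in the flat case. *Natural* means given by a universal polynomial formula in covariant derivatives and curvature. Which invariant operators have curved analogues?

### Linear conformal operators

In even dimension $n\ge4$, each irreducible finite-dimensional representation $V$ of $\mathfrak{so}(n+2,\mathbb C)$ gives a *long operator*
$$\Lambda_V:\Gamma(H_0(V))\to\Gamma(H_n(V))$$
on flat space. It joins the two ends of the Bernstein–Gelfand–Gelfand (BGG) resolution of $V$. The following was known.

- Every invariant operator between irreducible bundles that is not a long operator has a curved analogue (Eastwood–Slovák [ES]).
- For trivial $V$, the operator $\Lambda_V=\Delta^{n/2}$ has one (Graham–Jenne–Mason–Sparling [GJMS]).
- The other *scalar* long operators, $\Delta^k$ with $k>n/2$, have none (Graham [Gr] for $n=4$, $k=3$; Gover–Hirachi [GH] in general).

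Gover and Hirachi [GH, §1] state the expectation that none of the remaining long operators has a curved analogue. We prove this.

**Theorem A.** *Let $n\ge4$ be even, in any signature. If $V$ is nontrivial, then $\Lambda_V$ has no curved analogue. Hence, in every dimension $n\ge3$, a conformally invariant linear differential operator between irreducible tensor or spinor bundles has a curved analogue if and only if it is not one of these operators.*

For example, in even dimensions an odd power of the Dirac operator has a curved analogue if and only if its order is less than $n$. So the construction of Holland and Sparling [HS] is sharp. Our argument also gives a short new proof of the theorem of [GH].

### Lecomte's problem

A *quantization* is a differential right inverse of the principal symbol map. For densities on flat space, the existence of equivariant quantizations was decided in [L1] in the projective case. In the conformal case it was decided by Duval–Lecomte–Ovsienko [DLO] and Michel [Mi].

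On curved manifolds, the general existence theorems exclude a set of critical weights. See Bordemann [Bo], Hansoul [Ha], Mathonet–Radoux [MR], Čap–Šilhan [ČŠ] and Šilhan [Š]; an explicit projective formula for densities is in [Ra]. Curved analogues of scalar bilinear conformal operators were constructed by Case–Lin–Yuan [CLY]. The next two theorems place no restriction on the weights.

**Theorem B.** *An invariant multilinear differential operator between irreducible bundles on flat space has a curved analogue in each of these cases:*

1. *projective geometry, $n\ge2$;*
2. *conformal geometry, $n\ge3$ odd;*
3. *conformal geometry, $n\ge4$ even, when the total order is less than $n$.*

**Theorem C.** *Let $\lambda,\mu\in\mathbb R$ and $k\le\infty$. Consider projective geometry with $n\ge2$, or conformal geometry with $n\ge3$. The operators of order at most $k$ from $\lambda$-densities to $\mu$-densities admit a natural invariant quantization if and only if they admit an equivariant quantization on $\mathbb R^n$.*

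In even conformal dimensions this is delicate, because it fails for a single irreducible component of the symbols. Indeed, for functions $\sigma$ and $s>n/2$, the flat quantization $\sigma\mapsto\sigma\Delta^s$ has no curved analogue.

### CR geometry

On the CR sphere of dimension $2d+1$ there is an invariant power of the sub-Laplacian
$$P_{w,w'}:\mathcal E(w,w')\to\mathcal E(w-k,w'-k)$$
whenever $w-w'\in\mathbb Z$ and $k=d+1+w+w'$ is a positive integer. Gover and Graham [GG] obtained curved analogues when $(w,w')\notin\mathbb N_0^2$, when $w=w'=0$, and when $d=1$. The case $w=w'=1$ is treated in [HMM]. Gover and Hirachi [GH, §1] asked whether the result of [GG] is sharp. In contrast with Theorem A, there are no exceptions at all.

**Theorem D.** *Every $P_{w,w'}$ has a curved analogue on integrable Levi-nondegenerate CR manifolds, in every dimension.*

## 2. Conventions and quoted facts

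Let $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be the Lie algebra of projective or conformal vector fields on $\mathbb R^n$. Let $G_0$ be the structure group: $GL(n)$, $CO(p,q)$, or an oriented or spin version. Put $P=G_0\ltimes\exp\mathfrak g_1$. *Invariant* means invariant under $\mathfrak g$ and $G_0$. A $\mathfrak g$-equivariant quantization can be made invariant by averaging over the components of $G_0$. We complexify freely.

An irreducible bundle is one associated with an irreducible representation $\rho$ of $G_0$. Its *scaling dimension* is the eigenvalue of the dilation $x\cdot\partial$ on constant sections. Thus the conformal densities $\mathcal E[w]$ have scaling dimension $-w$. An invariant operator between irreducible bundles has constant coefficients and is homogeneous, with order determined by the scaling dimensions. In particular, an invariant operator from an irreducible bundle to itself is a scalar.

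Now take conformal geometry with $n\ge4$ even. Let $V$ have highest weight $(w,a_1,\dots,a_{n/2})$, where $w\ge a_1\ge\dots\ge|a_{n/2}|$. The bundles $H_0(V)$ and $H_n(V)$ have scaling dimensions $-w$ and $n+w$. We use three standard facts.

**(F1)** The kernel of the first BGG operator $D_0:\Gamma(H_0(V))\to\Gamma(H_1(V))$ on $\mathbb R^n$ is $V$. It consists of polynomial sections, and the dilation has eigenvalues in $[-w,w]$ on it.

**(F2)** There are invariant differential operators, the splitting operators,
$$S_0:\Gamma(H_0(V))\to C^\infty\otimes V,\qquad S_1:\Gamma(H_1(V))\to\Omega^1\otimes V,$$
such that $S_0v=1\otimes v$ for $v\in V$, and $dS_0=S_1D_0$. The operators $S_0$ and $D_0$ have curved analogues, with $C^\infty\otimes V$ replaced by the sections of the tractor bundle of $V$.

**(F3)** There is no nonzero invariant differential operator $\Gamma(H_1(V))\to\Gamma(H_n(V))$.

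For (F1) and (F2) see [ČSS]; the construction there also covers CR geometry. Fact (F3) is part of the flat classification [BC], [ES]. Besides scalars, the only operators within a BGG pattern are the differentials and the operators $H_i\to H_{n-i}$ with $i<n/2$.

## 3. Proof of Theorem A

We show that a curved analogue would force $\Lambda=\Lambda_V$ to factor invariantly through $D_0$. The argument combines linearization at the flat metric, also used in [Gr] and [GH], with the translation principle [ER]. Gover [Go] used the absence of a flat operator in a related way, to disprove strong invariance of operators on forms.

### Step 1. Linearization

Suppose $\Lambda$ has a curved analogue. A frame field $e$ on an open subset of $\mathbb R^n$ determines a metric, by declaring $e$ orthonormal, and it trivializes the bundles. For spinors, lift $e$ locally to a spin frame. The curved analogue becomes an operator $\Lambda[e]$ on vector-valued functions. Naturality and conformal invariance say that
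$$\Lambda[\varphi^*e](f\circ\varphi)=(\Lambda[e]f)\circ\varphi,\qquad
\Lambda[ea]\,\rho(a)^{-1}f=\rho(a)^{-1}\Lambda[e]f. \tag{1}$$
Here $\varphi$ is a local diffeomorphism, $a$ is a $G_0$-valued function, and $\rho$ denotes the source or target representation as appropriate.

Let $e_0$ be the standard frame. For a matrix-valued function $h$, put
$$\dot\Lambda(h)=\frac{d}{d\varepsilon}\Big|_{0}\Lambda[e_0(1+\varepsilon h)].$$
Then $\dot\Lambda(h)f$ is a bilinear differential operator in $h$ and $f$. Differentiating (1) gives
$$\dot\Lambda(DX)=[\Lambda,X],\qquad \dot\Lambda(A)=[\Lambda,\rho(A)], \tag{2}$$
for every vector field $X$ with Jacobian $DX$, and every $\mathfrak{co}(p,q)$-valued function $A$.

Let $\kappa$ be the projection of matrices onto their trace-free symmetric part. Its kernel is $\mathfrak{co}(p,q)$. For an arbitrary vector field $X$, define the Kosmann derivative
$$L_Xf=Xf-\rho\big(DX-\kappa(DX)\big)f.$$
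For $X\in\mathfrak g$ this is the usual action on sections. By (2),
$$\dot\Lambda(\kappa(DX))=\Lambda L_X-L_X\Lambda. \tag{3}$$

Two bilinear operators here are invariant.

- The operator $(X,f)\mapsto L_Xf$ is invariant. It is obtained by lifting $X$ to the frame bundle and projecting the lift to the conformal frame bundle along a $G_0$-invariant complement.
- The operator $(h,f)\mapsto\dot\Lambda(h)f$ is invariant, with $h$ regarded as a field of endomorphisms. Indeed, if $\varphi$ is conformal and $\varphi^*e_0=e_0a$, then
$$\varphi^*\big(e_0(1+\varepsilon h)\big)=e_0\big(1+\varepsilon\,a(h\circ\varphi)a^{-1}\big)a,$$
and the claim follows from (1).

The dilation has eigenvalues at most $w$ on $V$, and at least $n+w$ on polynomial sections of $H_n(V)$. Hence $\Lambda$ annihilates $V$, and (3) gives
$$\dot\Lambda(\kappa(DX))\,v=\Lambda(L_Xv)\qquad\text{for all }v\in V\text{ and all vector fields }X. \tag{4}$$

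### Step 2. The Casimir identity

Let $X_a$ and $X^a$ be bases of $\mathfrak g$ that are dual for the Killing form, and let $v_i$ be a basis of $V$. For $f\in\Gamma(H_0(V))$, write $S_0f=\sum_i f_i\otimes v_i$. We claim that
$$\sum_{a,i}L_{f_iX_a}(X^av_i)=c_Vf, \tag{5}$$
where $c_V$ is the eigenvalue of the Casimir element on $V$.

The left side is the composite of the invariant operators
$$\Gamma(H_0)\xrightarrow{S_0}C^\infty\otimes V\to C^\infty\otimes\mathfrak g\otimes V\to \mathrm{Vect}\otimes V\xrightarrow{L}\Gamma(H_0).$$
It is therefore a scalar. On $f=v\in V$ we have $S_0v=1\otimes v$, so it equals $\sum_aX_aX^av=c_Vv$. This proves (5).

### Step 3. Factorization

Define a differential operator $R:\Omega^1\otimes V\to\Gamma(H_n(V))$ by
$$R(\alpha\otimes v)=\sum_a\dot\Lambda\big(\kappa(X_a\otimes\alpha)\big)(X^av).$$
It is invariant by Step 1. Since $X_a$ is conformal, $\kappa(D(f_iX_a))=\kappa(X_a\otimes df_i)$. Apply $\Lambda$ to (5), and use (4) and (F2):
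$$c_V\Lambda f=\sum_{a,i}\dot\Lambda\big(\kappa(X_a\otimes df_i)\big)(X^av_i)=R\,dS_0f=(RS_1)D_0f.$$

The operator $RS_1$ is invariant and maps $\Gamma(H_1(V))$ to $\Gamma(H_n(V))$. It vanishes by (F3), so $c_V\Lambda=0$. But $c_V\ne0$ when $V$ is nontrivial. This contradiction proves nonexistence. The existence half of the classification is [ES] and [GJMS]. ∎

## 4. Proof of Theorem B

We construct at each point a chart that is canonical up to the action of $P$, and apply the flat operator in that chart. In projective geometry such charts go back to Veblen and Thomas [VT]. Their description by the exponential map of a cone appears in [ČGH].

### Cones

In both geometries there is a manifold $\widetilde M$ with a torsion-free connection $\widetilde\nabla$ and affine dilations $\delta_s$, $s>0$. The generator $T$ of the dilations satisfies $\widetilde\nabla T=\mathrm{Id}$. Since $T$ is affine and $\widetilde\nabla^2T=0$, the curvature satisfies
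$$\widetilde R(T,\cdot)=0. \tag{6}$$

In projective geometry, $\widetilde M\to M$ is the Thomas cone. It depends only on the projective structure; see [Bo], [ČGH].

In conformal geometry, we use the Fefferman–Graham ambient metric
$$\tilde g=2\varrho\,dt^2+2t\,dt\,d\varrho+t^2g_\varrho,\qquad g_0=g,\qquad T=t\partial_t. \tag{7}$$
The hypersurface $\tilde g(T,T)=0$ is the ray bundle of metrics in the conformal class. We use the following results of [FG, Chapters 2–3].

- The Taylor coefficients $\partial_\varrho^ag_\varrho|_{\varrho=0}$ are natural tensors of $g$. This holds for all $a$ if $n$ is odd, and for $a<n/2$ if $n$ is even.
- For any other metric in the conformal class, a homogeneous diffeomorphism fixing the ray bundle turns (7) into an ambient metric of the same form for that metric.

### Canonical charts

Fix $x\in M$ and a point $z$ of the ray over $x$. Put $\mathbb T=T_z\widetilde M$. For $v\in\mathbb T$ near $T_z$, set
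$$\gamma(r)=\exp_z\big(r(v-T_z)\big),\qquad\Psi(v)=\gamma(1).$$
Let $\tau_v$ be parallel transport along $\gamma$ from $r=0$ to $r=1$. The field $T-r\gamma'$ is parallel, so
$$\tau_v(v)=T_{\Psi(v)}. \tag{8}$$

By (6), $r(T-r\gamma')$ is a Jacobi field. It vanishes at $r=0$ and has initial derivative $T_z$. Hence $d\Psi_v(T_z)=T-\gamma'(1)$. Also $d\Psi_v(v-T_z)=\gamma'(1)$. Adding these gives $d\Psi_v(v)=T$, that is,
$$\Psi(sv)=\delta_s\Psi(v). \tag{9}$$

In the projective case, (9) shows that $\Psi$ induces a germ of diffeomorphism $\Phi$ from the space of rays in $\mathbb T$ to $M$. Its differential identifies the frame bundles.

In the conformal case, (8) gives $\tilde g(T,T)|_{\Psi(v)}=\tilde g_z(v,v)$. So $\Psi$ induces a germ of diffeomorphism $\Phi$ from the quadric of null rays in $\mathbb T$ to $M$. For null $v$, the map $\tau_v$ induces an isometry $v^\perp/v\to T^\perp/T$. This is a conformal linear map from the tangent space of the quadric at $[v]$ to $T_{\Phi[v]}M$.

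This map depends only on the ray $[v]$. Indeed, $T$ is tangent to the surface $\Psi(\mathrm{span}(T_z,v))$, so the connection is flat along that surface by (6). Parallel transport along a ray is $s^{-1}\delta_{s*}$. Hence $\tau_{sv}(s\xi)=\delta_{s*}\tau_v(\xi)$, as required. We obtain an isomorphism of conformal frame bundles covering $\Phi$. Its germ lifts to spin frames.

### Transfer of operators

Let $B$ be the flat operator. Since $B$ is $P$-invariant, it is well defined at the base point $[T_z]$ of the model built from $\mathbb T$. Given sections near $x$, pull them back by the isomorphism of frame bundles, apply $B$, and evaluate at $[T_z]$. This defines an operator $B^M$ at $x$.

The result does not depend on $z$, because $\delta_s$ carries the construction at $z$ to the construction at $\delta_sz$. On flat space we have $B^M=B$.

The Taylor coefficients of the exponential map and of parallel transport are universal polynomials in the jets of the Christoffel symbols. Therefore, in normal coordinates at $x$, the coefficients of $B^M$ are universal polynomials in the jets of the chosen connection, or of $g_\varrho$. This proves cases 1 and 2.

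For case 3, let $B$ have total order $m<n$. Replacing $g_\varrho$ by $c^2g_{\varrho/c^2}$ in (7) is only a change of the coordinates $t,\varrho$. So every monomial in $B^M$ has weight $m$, where an $x$-derivative has weight 1 and a $\varrho$-derivative has weight 2. Only coefficients $\partial_\varrho^ag_\varrho$ with $a\le m/2<n/2$ can occur, and these are natural tensors. ∎

## 5. Proof of Theorem C

A natural invariant quantization restricts to an equivariant one on flat space. Conversely, any curved analogue of a flat quantization is a quantization, because curvature terms have lower order by homogeneity. By Theorem B, it remains to treat conformal geometry with $n\ge4$ even.

Write the operators as maps $\mathcal E[w_1]\to\mathcal E[-n-w_2]$. Thus $w_1=-n\lambda$ and $w_2=n(\mu-1)$. Put
$$N=w_1+w_2,\qquad \beta_i=w_i+n/2.$$
The symbols split into irreducible components indexed by pairs $(j,s)$. The component $(j,s)$ corresponds to the leading term $\sigma^{a_1\dots a_j}\partial_{a_1}\cdots\partial_{a_j}\Delta^s$ with $\sigma$ trace-free. Its order is $m=j+2s$.

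Call $(j,s)$ *critical* if $N$ is an integer and at least one of the following holds:

- **type D:** $j+2s-1\le N\le 2j+2s-2$;
- **type G:** $s+1\le N+n\le 2s$;
- **type L:** $j+s\le N+n/2\le j+2s-1$.

Šilhan [Š, Theorem 3.3] proved that every noncritical component has a natural invariant quantization. His weight $\delta'$ equals $2s-n-N$.

### Necessary conditions on flat space

Let $Q$ be a flat quantization of $(j,s)$. Integration by parts,
$$\int f_2\,Q(\sigma)f_1=\int\langle\sigma,J(f_1,f_2)\rangle,$$
defines an invariant bilinear operator $J$ of order $m$. Its values lie in a bundle $F$ of trace-free symmetric $j$-tensors, of scaling dimension $m-N$. A curved analogue of $J$ gives one of $Q$ by taking adjoints.

Contract $J$ with a null vector $z$, and write $p_i$ for the derivative acting on $f_i$. Then $J$ becomes a polynomial in $u=z\cdot p_1$, $v=z\cdot p_2$ and the inner products of $p_1,p_2$. The symbol condition says
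$$J|_{p_2=-p_1}=u^j|p_1|^{2s}. \tag{10}$$
The field $Z_b=|x|^2\,b\cdot\partial-2(b\cdot x)\,x\cdot\partial$ acts on $\mathcal E[w]$ as $Z_b+2w\,b\cdot x$. Invariance of $J$ under it reads
$$\sum_{i=1,2}\Big((b\cdot p_i)\Delta_{p_i}-2(p_i\cdot\partial_{p_i}-w_i)\,b\cdot\partial_{p_i}\Big)J=0. \tag{11}$$

The next lemma belongs to the flat theory of [DLO], [Mi]. We include a proof.

**Lemma 1.** *Assume that the indicated component has a flat quantization.*

*(a) If $(j,0)$ is of type D, then $w_1,w_2\in\mathbb N_0$.*

*(b) If $(j,1)$ is of type L, then $\beta_1=1$ or $\beta_2=1$.*

*(c) If $(0,s)$ is of type G, then $\beta_1,\beta_2\in\{1,\dots,s\}$.*

*Proof.* (a) Here $J=J(u,v)$, and (11) is $\Omega J=0$, where
$$\Omega=u\partial_u^2+v\partial_v^2-w_1\partial_u-w_2\partial_v.$$
If $w_1\notin\mathbb N_0$, this equation determines every coefficient of $J$ recursively from that of $v^j$. So the solution of degree $j$ is unique up to scale.

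Put $l=2j-1-N$, so that $1\le l\le j$. By counting dimensions, there is a nonzero $C\in\ker\Omega$ of degree $j-l$. Then
$$\Omega\big((u+v)^lC\big)=l(2j-l-1-N)(u+v)^{l-1}C=0.$$
Thus $u+v$ divides $J$, contradicting (10). The same argument applies to $w_2$.

(b) Write $J=|p_1|^2A+|p_2|^2B+(p_1\cdot p_2)C$, where $A,B,C$ are homogeneous of degree $j$ in $u,v$. The coefficient of $b\cdot p_1$ in (11) gives
$$2(\beta_1-1)A+v(C_u-C_v)+w_2C=0.$$
At $(u,v)=(1,-1)$, Euler's identity turns this into $2(\beta_1-1)A=(j-w_2)C$. Type L means $j-w_2=\beta_1-1$. So at this point $(\beta_1-1)(2A-C)=0$, and by symmetry $(\beta_2-1)(2B-C)=0$. But (10) says $A+B-C=1$ there. Hence some $\beta_i$ equals 1.

(c) Put $a_i=s-\beta_i$ and $l=a_1+a_2+1$. Type G means that $l\in\{1,\dots,s\}$. The symbols are densities of weight $l-1$.

Take $b\neq0$ null and put $t=b\cdot x$, so that $Z_bt=-2t^2$. On symbols, $Z_b\cdot t^i=2(l-1-i)t^{i+1}$. Hence $Z_b^l$ annihilates the symbol 1, and so it annihilates $Q(1)=\Delta^s$.

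Since $\Delta^s$ is invariant when $a_1=a_2=0$, the action on operators is
$$Z_b\cdot(t^i\Delta^st^h)=2(a_2-i)\,t^{i+1}\Delta^st^h+2(a_1-h)\,t^i\Delta^st^{h+1}.$$
Writing $[a]_i=a(a-1)\cdots(a-i+1)$, we obtain
$$\sum_{i=0}^l\binom li[a_2]_i[a_1]_{l-i}\;t^i\Delta^st^{l-i}=0.$$
The $l+1$ operators $t^i\Delta^st^{l-i}$ are linearly independent. Indeed, their span contains the operators $t^{l-i}(\operatorname{ad}t)^i\Delta^s$, which are nonzero because $l\le s$, and have distinct orders. Hence $[a_1]_l=[a_2]_l=0$, which proves (c). ∎

### Lifting type D

**Lemma 2.** *If $(j,s)$ is of type D and $w_1,w_2\in\mathbb N_0$, then $J$ has a curved analogue.*

*Proof.* We have $\mathcal E[w_i]=H_0(V_i)$, where $V_i$ has highest weight $(w_i,0,\dots,0)$. The operator $D_0$ on this bundle is homogeneous of order $w_i+1$. So $V_i$ is graded and contains all polynomials of degree at most $w_i$.

*Splitting $J$.* By Frobenius reciprocity, $\Gamma(F)$ contains a nonzero finite-dimensional submodule only if $F=H_0(V)$ for some $V$. That would force the scaling dimension of $F$ to be at most $-j$. In type D it is $m-N\ge2-j$. Therefore $J(V_1,V_2)=0$.

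Write $J=\sum_{a+b=m}J^{a,b}$, according to the number of derivatives on each argument. The terms with $a\le w_1$ and $b\le w_2$ vanish, since $J(V_1,V_2)=0$. No term has both $a>w_1$ and $b>w_2$, since $m\le N+1$. So
$$J=J'+J'',\qquad J'=\sum_{b>w_2}J^{a,b},\qquad J''=\sum_{a>w_1}J^{a,b}.$$

Evaluate at the origin, and regard these as bilinear forms on polynomials. Then $J'$ vanishes when its second argument lies in $V_2$, and $J''$ vanishes when its first argument lies in $V_1$. The same holds for $Z\cdot J'$ and $Z\cdot J''$, for $Z\in\mathfrak g_1$. Thus $Z\cdot J'$ has only terms with $b>w_2$, and $Z\cdot J''$ has only terms with $a>w_1$. They have total degree $m-1$ and sum to zero, so both vanish. Hence $J'$ and $J''$ are invariant. By symmetry it suffices to lift $J'$.

*Lifting $J'$.* Put $r=m-w_2-1\le w_1$. We may assume $r\ge0$, since otherwise $J'=0$. Let $A$ be the $P$-module of $r$-jets of $f_1$ at the origin, and let $Y$ be the $P$-module of $r$-jets of sections $D_0f_2$. Then $J'$ is given by a $P$-map $\phi$ from $A\otimes Y$ to the fibre $F_0$.

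By irreducibility, $V_1=S(\mathfrak g_1)\cdot1$. Since $r\le w_1$, a dimension count gives
$$A\cong \big(S(\mathfrak g_1)/S^{>r}(\mathfrak g_1)\big)\cdot1.$$

On any conformal manifold, the iterated first jet bundle $(J^1)^rH_1(V_2)$ is associated with a $P$-module $\overline Y$; see [ČSS]. This module contains $Y$.

With the diagonal action, $S(\mathfrak g_1)\otimes\overline Y$ is a free $S(\mathfrak g_1)$-module on $1\otimes\overline Y$. So $P$-maps from it to $F_0$ correspond bijectively to $G_0$-maps on $1\otimes\overline Y$. The same holds with $Y$ in place of $\overline Y$.

By complete reducibility, extend $\phi|_{1\otimes Y}$ to a $G_0$-map on $1\otimes\overline Y$. The corresponding $P$-map vanishes on $S^{>r}(\mathfrak g_1)\otimes\overline Y$, where all dilation eigenvalues exceed that of $F_0$. It therefore gives a $P$-map $\bar\phi:A\otimes\overline Y\to F_0$ extending $\phi$.

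Let $\pi:V_1\to A$ be the projection. The operator
$$(f_1,f_2)\mapsto\bar\phi\big(\pi S_0f_1\otimes(j^1)^rD_0f_2\big)$$
is natural and conformally invariant. On flat space, $\pi S_0f_1$ is the $r$-jet of $f_1$. At the origin this holds for polynomials of degree at most $r$ by (F2), and for higher degrees by homogeneity. So the displayed operator is a curved analogue of $J'$. ∎

### Conclusion of the proof

Assume that all components of order at most $k$ have flat quantizations. Let $(j,s)$ be a critical component of order $m\le k$. We must quantize it naturally.

**Case $N\ge0$.** Suppose $(j,s)$ is of type G or L. Then $k\ge N+n/2+1$. So the type D component $(N+1,0)$ and the type L component $(N+n/2-1,1)$ both have flat quantizations. Lemma 1(a) gives $w_1,w_2\ge0$, while Lemma 1(b) gives $w_i=1-n/2<0$ for some $i$. This is impossible.

Thus $(j,s)$ is of type D. Then $(j+s,0)$ is also of type D, and its order is at most $k$. Lemma 1(a) gives $w_1,w_2\in\mathbb N_0$, and Lemma 2 applies.

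**Case $N<0$.** Type D cannot occur. In type L we have $m\le2(j+s)\le2N+n<n$, so Theorem B applies.

Suppose finally that $(j,s)$ is of type G and not of type L. Put $s_0=\lceil(N+n)/2\rceil$. Then $s_0\le\min(s,n/2)$, and $(0,s_0)$ is of type G. Lemma 1(c) gives $\beta_1,\beta_2\in\{1,\dots,s_0\}$. Since $\beta_1\le n/2$, the operator $\Delta^{\beta_1}$ has a curved analogue [GJMS],
$$\mathcal P:\mathcal E[w_1]\to\mathcal E[w_1-2\beta_1].$$

Consider the component $(j,s-\beta_1)$ for the weights $(w_1-2\beta_1,w_2)$. It has the same symbol bundle, and it is noncritical:

- Type D is excluded because $N-2\beta_1<0$.
- Type G would imply $\beta_2\ge s+1$.
- Type L would imply $j+s+\beta_1\le N+n/2\le j+2s-1$, so that $(j,s)$ itself would be of type L.

Šilhan's theorem gives a natural quantization $Q'$ of this component. Then $\sigma\mapsto Q'(\sigma)\circ\mathcal P$ is a natural invariant quantization of $(j,s)$. ∎

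## 6. Proof of Theorem D

By [GG] we may assume $w,w'\in\mathbb N_0$. We first extend the critical operator $P_{0,0}$ to tractor bundles, and then translate it.

We work with a hypersurface $M\subset\mathbb C^{d+1}$. The construction is natural in Fefferman's sense: in Chern–Moser normal coordinates at a point, its coefficients are universal polynomials in finitely many Taylor coefficients of the defining function. It therefore applies to all integrable CR structures, since these are formally embeddable at each point.

### The ambient space

Let $r$ be Fefferman's homogeneous approximate solution of the Monge–Ampère equation on $\mathbb C^*\times\mathbb C^{d+1}$. It defines $\mathcal N=\mathbb C^*\times M$, and it is biholomorphically invariant and unique modulo $r^{d+3}$. See [F] and [HMM, §2.2].

Let $\nabla$ be the connection of the Kähler metric $g_{A\bar B}=\partial_A\partial_{\bar B}r$. Let $Z$ be the holomorphic Euler field. Then $r^A=Z^A$, $r^Ar_A=r$ and $\nabla_AZ^B=\delta_A^B$.

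Say that a tensor $F$ has *weight $\nu$* if $\nabla_ZF=\nabla_{\bar Z}F=\nu F$. This is a homogeneity condition under $\mathbb C^*$, so it does not depend on $r$. Tensors of weight 0 along $\mathcal N$ are the sections of the CR tractor bundles [Č].

Put $\square=g^{A\bar B}\nabla_A\nabla_{\bar B}$. If $F$ has weight $-l$, the Leibniz rule gives
$$\square(r^lF)=l(d+1-l)\,r^{l-1}F+r^l\square F. \tag{12}$$

Let $\mathcal V$ be a tractor bundle. By (12), any section $f$ of $\mathcal V$ has an extension $F$ of weight 0 with $\square F=O(r^d)$. This extension is unique modulo $r^{d+1}$, and
$$P^{\mathcal V}f=(r^{-d}\square F)|_{\mathcal N}\in\Gamma\big(\mathcal V\otimes\mathcal E(-d-1,-d-1)\big)$$
does not depend on its choice. For functions, this is the ambient construction of $P_{0,0}$ in [GG], up to a nonzero constant.

**Lemma 3.** *The operator $P^{\mathcal V}$ does not depend on the choice of $r$.*

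*Proof.* Changing $r$ by $O(r^{d+3})$ changes the metric to $\hat g=g+h$, where $h=r^{d+1}h'$ has weight 0. Regard $h$ as an endomorphism. The connection changes by
$$\Gamma_A=(1+h)^{-1}\nabla_Ah=(d+1)r^dr_Ah'+O(r^{d+1})$$
on unbarred indices, and by the conjugate expression $\Gamma_{\bar B}$ on barred indices. The inverse metric changes by $O(r^{d+1})$. So, for $F$ of weight 0,
$$\hat\square F-\square F=g^{A\bar B}\Big(\Gamma_A\nabla_{\bar B}F+\Gamma_{\bar B}\nabla_AF+(\nabla_A\Gamma_{\bar B})F+\Gamma_A\Gamma_{\bar B}F\Big)+O(r^{d+1}).$$

We estimate the four terms.

- The first two are $O(r^{d+1})$, because $\nabla_ZF=\nabla_{\bar Z}F=0$.
- The coefficient of the third is $\square h+O(r^{2d})$. By (12) with $l=d+1$, we have $\square h=O(r^{d+1})$.
- The fourth is $O(r^{2d})$.

Since $2d\ge d+1$, it follows that $\hat\square F=\square F+O(r^{d+1})$. ∎

### Translation

Let $V$ be the irreducible representation with $H_0(V)=\mathcal E(w,w')$, and let $\mathcal V$ be its tractor bundle. Then $H_0(V^*)=\mathcal E(w',w)$, and $\mathcal E(-d-1,-d-1)$ is the bundle of volume densities.

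Let $S_0$ be the splitting operator of $V$, and let $S^\dagger$ be the formal transpose of the splitting operator of $V^*$. By Lemma 3,
$$S^\dagger P^{\mathcal V}S_0:\mathcal E(w,w')\to\mathcal E(-d-1-w',-d-1-w)=\mathcal E(w-k,w'-k)$$
is natural and CR invariant.

On the flat model, the invariant operators between two line bundles form a space of dimension at most one [Le]. So it suffices to show that our operator is nonzero there. On the flat model, $P^{\mathcal V}$ is a nonzero multiple of $P_{0,0}\otimes1$ acting on $C^\infty\otimes V$.

Take dual bases $v_i$ of $V$ and $v^i$ of $V^*$. The operator
$$u\mapsto\sum_i\langle S_0(uv_i),v^i\rangle$$
on functions is invariant, hence a scalar. Setting $u=1$ shows that the scalar is $\dim V$. Thus every function is a sum of components of sections $S_0f$. Since $P_{0,0}\ne0$, it follows that $P^{\mathcal V}S_0\ne0$.

The Casimir element acts on $\Gamma(H_0(V))$ by $c_V$. By Kostant's theorem [K], $H_0(V^*)$ is the only composition factor of $\mathcal V^*$ on whose sections it acts by $c_V$. Dually, the only such factor of $\mathcal V\otimes\mathcal E(-d-1,-d-1)$ is the subbundle
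$$H_0(V^*)^*\otimes\mathcal E(-d-1,-d-1).$$
So $P^{\mathcal V}S_0$ takes values in this subbundle. There $S^\dagger$ is the identity, because the splitting operator is a right inverse of the projection $\mathcal V^*\to H_0(V^*)$. Hence $S^\dagger P^{\mathcal V}S_0\ne0$. ∎

## References

[BC] B. Boe, D. Collingwood, A comparison theory for the structure of induced representations I, II, *J. Algebra* 94 (1985); *Math. Z.* 190 (1985).

[Bo] M. Bordemann, Sur l'existence d'une prescription d'ordre naturelle projectivement invariante, arXiv:math/0208171.

[Č] A. Čap, Parabolic geometries, CR-tractors, and the Fefferman construction, *Differential Geom. Appl.* 17 (2002).

[ČGH] A. Čap, A. R. Gover, M. Hammerl, Projective BGG equations, algebraic sets, and compactifications of Einstein geometries, *J. London Math. Soc.* 86 (2012).

[ČŠ] A. Čap, J. Šilhan, Equivariant quantizations for AHS-structures, arXiv:0904.3278.

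[ČSS] A. Čap, J. Slovák, V. Souček, Bernstein–Gelfand–Gelfand sequences, *Ann. of Math.* 154 (2001).

[CLY] J. Case, Y.-J. Lin, W. Yuan, Curved versions of the Ovsienko–Redou operators, arXiv:2206.02476.

[DLO] C. Duval, P. Lecomte, V. Ovsienko, Conformally equivariant quantization: existence and uniqueness, *Ann. Inst. Fourier* 49 (1999).

[ER] M. Eastwood, J. Rice, Conformally invariant differential operators on Minkowski space and their curved analogues, *Comm. Math. Phys.* 109 (1987).

[ES] M. Eastwood, J. Slovák, Semiholonomic Verma modules, *J. Algebra* 197 (1997).

[F] C. Fefferman, Monge–Ampère equations, the Bergman kernel, and geometry of pseudoconvex domains, *Ann. of Math.* 103 (1976).

[FG] C. Fefferman, C. R. Graham, *The Ambient Metric*, Ann. of Math. Studies 178 (2012).

[Go] A. R. Gover, Conformal de Rham Hodge theory and operators generalising the Q-curvature, arXiv:math/0404004.

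[GG] A. R. Gover, C. R. Graham, CR invariant powers of the sub-Laplacian, *J. Reine Angew. Math.* 583 (2005).

[GH] A. R. Gover, K. Hirachi, Conformally invariant powers of the Laplacian: a complete non-existence theorem, *J. Amer. Math. Soc.* 17 (2004).

[Gr] C. R. Graham, Conformally invariant powers of the Laplacian II: Nonexistence, *J. London Math. Soc.* 46 (1992).

[GJMS] C. R. Graham, R. Jenne, L. Mason, G. Sparling, Conformally invariant powers of the Laplacian I: Existence, *J. London Math. Soc.* 46 (1992).

[Ha] S. Hansoul, Existence of natural and projectively equivariant quantizations, arXiv:math/0601518.

[HMM] K. Hirachi, T. Marugame, Y. Matsumoto, Variation of total Q-prime curvature on CR manifolds (with an appendix by A. R. Gover and K. Hirachi), arXiv:1510.03221.

[HS] J. Holland, G. Sparling, Conformally invariant powers of the ambient Dirac operator, arXiv:math/0112033.

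[K] B. Kostant, Lie algebra cohomology and the generalized Borel–Weil theorem, *Ann. of Math.* 74 (1961).

[L1] P. Lecomte, On the cohomology of $sl(m+1,\mathbb R)$ acting on differential operators and $sl(m+1,\mathbb R)$-equivariant symbol, *Indag. Math.* 11 (2000).

[L2] P. Lecomte, Towards projectively equivariant quantization, *Progr. Theoret. Phys. Suppl.* 144 (2001).

[Le] J. Lepowsky, Uniqueness of embeddings of certain induced modules, *Proc. Amer. Math. Soc.* 56 (1976).

[MR] P. Mathonet, F. Radoux, Existence of natural and conformally invariant quantizations of arbitrary symbols, arXiv:0811.3710.

[Mi] J.-P. Michel, Conformally equivariant quantization: a complete classification, *SIGMA* 8 (2012), 022.

[Ra] F. Radoux, Explicit formula for the natural and projectively equivariant quantization, arXiv:math/0606522.

[Š] J. Šilhan, Conformally invariant quantization: towards complete classification, arXiv:0903.4798.

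[VT] O. Veblen, J. M. Thomas, Projective normal coordinates for the geometry of paths, *Proc. Natl. Acad. Sci. USA* 11 (1925).
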